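# Optimal decay rates for passive scalars in analytic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast a passive scalar on the torus $\mathbb T^d$ can decay when the diffusivity is fixed and the velocity is real analytic in space, uniformly in time. The classical lower bound for the $L^2$ norm is double exponential, while the Batchelor scale conjecture predicts an exponential one. We prove the lower bound $e^{-Ct^5}$. It is optimal in every dimension $d\ge2$: there are arbitrarily small analytic incompressible flows for which a solution decays like $e^{-ct^5}$. In particular, the conjecture fails for analytic flows in the plane. As an application, we lower from $1$ to $4/5$ the exponent in the logarithmic bound for Dirichlet quotients on the attractor of the two-dimensional Navier–Stokes equations with analytic force.

## 1. Introduction

### 1.1. Motivations

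A scalar carried by an incompressible flow $u$ on $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ satisfies
$$
\partial_t\theta-\nu\Delta\theta+u\cdot\nabla\theta=0. \tag{1.1}
$$
Its norm decays according to
$$
\frac{d}{dt}\log\|\theta\|_{L^2}=-\nu\Lambda(t),\qquad \Lambda(t):=\frac{\|\nabla\theta(t)\|_{L^2}^2}{\|\theta(t)\|_{L^2}^2}. \tag{1.2}
$$
The length $\Lambda^{-1/2}$ is the typical width of the filaments of $\theta$. Stirring makes the filaments thinner, and diffusion erases the thinnest ones. Batchelor [Ba] predicted that the two effects balance at a positive length. We ask how fast $\Lambda$ can grow when $\nu>0$ is fixed and $u$ stays bounded in a given norm.

For bounded or Lipschitz velocities, the logarithmic convexity method [AN] gives $\Lambda(t)\le e^{Ct}\Lambda(0)$. Thus $\theta$ decays at most double exponentially; see Poon [Po] and Miles and Doering [MD]. The numerical experiments in [MD] led to the conjecture that $\Lambda$ stays bounded, so that the decay is at most exponential. This is known as the Batchelor scale conjecture. An exponential lower bound was proved by Hairer, Punshon-Smith, Rosati and Yoo [HPRY] for velocities solving the stochastic Navier–Stokes equations.

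In the opposite direction, Krymskii, Logunov and Pagano [KLP] obtained double exponential decay with a bounded complex drift. The work closest to ours is that of Rowan [Ro], who constructed incompressible flows with faster than exponential decay in three cases:

- double exponential decay for a bounded flow on $\mathbb T^2$;
- decay $e^{-ct^2}$ for a Lipschitz flow on $\mathbb T^3$;
- some superexponential decay for a flow in $L^\infty_tC^\infty_x$ on $\mathbb T^4$.

These results, which are the latest we know of, leave two questions open. Can a regular flow in dimension two, or a smooth flow in dimension three, produce superexponential decay? Does regularity of the flow improve the double exponential bound? We answer both for analytic flows, with matching rates.

One step of our lower bound draws on an idea of Niu, Xu and Zhuge [NXZ] from multiscale elliptic homogenization. They showed that analytic coefficients couple different scales only with exponentially small strength. They exploited this through regularized correctors, estimated in analytic norms, which treat the interacting scales together. They also showed that one exponentially small resonant harmonic accounts for the remaining error. We use exponentially weak coupling to remove distant scales; our correctors and the small harmonic in our counterexample loosely resemble theirs.

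### 1.2. Main results

We assume that $u$ is measurable in time and real analytic in space: there are $A,\sigma>0$ such that
$$
|\widehat u(m,t)|\le Ae^{-\sigma|m|}\qquad\text{for all } m\in\mathbb Z^d,\ t\ge0. \tag{1.3}
$$

**Theorem 1.1.** *Let $d\ge1$ and let $u$ satisfy (1.3). Every solution of (1.1) with $0\ne\theta(0)\in H^1(\mathbb T^d)$ satisfies*
$$
\Lambda(t)\le C\big(1+\Lambda(0)+t^4\big) \tag{1.4}
$$
*and*
$$
\|\theta(t)\|_{L^2}\ge \|\theta(0)\|_{L^2}\exp\big(-C(t+\Lambda(0)t+t^5)\big), \tag{1.5}
$$
*where $C$ depends only on $d,\nu,A$ and $\sigma$.*

Incompressibility is not needed in Theorem 1.1. The next theorem shows that both exponents are attained by incompressible flows.

**Theorem 1.2.** *Let $d\ge2$ and $\nu,A,\sigma>0$. There exist a real divergence-free field $u\in C^\infty(\mathbb T^d\times[0,\infty))$ satisfying (1.3), a vector $k\in\mathbb Z^d\setminus\{0\}$ and $c>0$ such that the solution of (1.1) with $\theta(0)=\cos(k\cdot x)$ satisfies*
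$$
\Lambda(t)\ge ct^4,\qquad \|\theta(t)\|_{L^2}\le e^{-ct^5}\|\theta(0)\|_{L^2}\qquad\text{for all } t\ge0.
$$

The proof of Theorem 1.1 also applies to the difference of two solutions of the Navier–Stokes equations.

**Corollary 1.3.** *Consider the Navier–Stokes equations on $\mathbb T^2$, for mean-zero velocities, with a time-independent, real analytic, mean-zero force. There are $C,M>0$ such that any two distinct points $u_1,u_2$ of the global attractor satisfy, with $w=u_1-u_2$,*
$$
\frac{\|\nabla w\|_{L^2}^2}{\|w\|_{L^2}^2}\le\frac{\|\Delta w\|_{L^2}}{\|w\|_{L^2}}\le C\Big(\log\frac{M}{\|w\|_{L^2}}\Big)^{4/5}.
$$

Kukavica [Ku] bounded the first quotient by the first power of the logarithm; see also [PR]. The exponent $0$ would follow from the existence of a suitable Lipschitz inertial manifold, which is not known.

**Remark 1.4.** The flow in Theorem 1.2 is built for one initial datum, and its time derivatives are not bounded as $t\to\infty$. Our results do not decide the conjecture for time-periodic or generic flows. Nor do they give the optimal rate for flows of finite smoothness.

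### 1.3. Strategy of the proof

The exponent comes from the following heuristic count. Suppose that $\theta$ lives at frequencies $|k|\approx K$. A harmonic $m$ of the flow couples $k$ to $k+m$ with strength $K$, and the decay rates of these two modes differ by about $2k\cdot m$. The modes with $|k\cdot m|\lesssim\sqrt K$ are resonant, and the flow can change their decay rates by about $K$. To profit from this, the solution must be handed from one such mode to another at distance about $\sqrt K$. By analyticity, the coupling across this distance is $e^{-c\sqrt K}$. A rate difference of size $K$ makes up for it in time $K^{-1/2}$. Hence $\Lambda'\approx K^{3/2}\approx\Lambda^{3/4}$, which gives $\Lambda\approx t^4$.

**Removal of distant scales.** Frequencies far from $K$ are coupled to the solution only by exponentially small amounts. We use this to replace the drift by an operator with a bounded entire symbol.

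**Regularized correctors.** The corrector equation that would eliminate the drift degenerates at the resonant modes. As in [NXZ], we regularize it and estimate all harmonics together in analytic norms. We lower the regularization threshold continuously to $\sqrt K$, in the manner of the flow equations of Wegner [We] and the continuous averaging of Treschev [Tr]. Conjugations that average a first-order term are also used for damped waves [Sj]. Our conjugation may have norm $e^{C\sqrt K}$, but analyticity keeps the conjugated operator under control. Its commutator with its adjoint has size $K^{3/2}$ instead of $K^2$, and a Carleman estimate then gives (1.4).

**Exact transfer between modes.** We find a traveling shear under which a higher mode decays more slowly than a lower one. The higher mode is seeded by an exponentially small harmonic and then takes over. Passing a solution from mode to mode is a classical device for counterexamples to unique continuation; see [Me, KLP, Ro]. We make each transfer exact by prescribing the modulus of the solution and solving for its phase and for the velocity.

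Section 2 fixes notation. Section 3 constructs the correctors and the effective operator. Section 4 proves Theorem 1.1 and Corollary 1.3, and Section 5 proves Theorem 1.2. No result of [NXZ] is used in the proofs.

## 2. Notations and preliminaries

By rescaling time we take $\nu=1$. We write $H=-\Delta$, and $\rho(D)$ for the Fourier multiplier with symbol $\rho(k)$.

**A general equation.** In Sections 2–4 we consider
$$
\partial_t\theta+H\theta+\mathcal B(t)\theta=0,\qquad \mathcal B=\sum_{l=1}^Lb_l(x,t)\rho_l(D), \tag{2.1}
$$
under the following assumptions:

- each $b_l$ has mean zero in $x$ and satisfies (1.3);
- each $\rho_l$ is harmonic in $\mathbb R^d\setminus\{0\}$, with $|\rho_l(k)|\le|k|$ for $|k|\ge1$ and $\rho_l(0)=0$.

Equation (1.1) takes this form, with $\rho_l(k)=ik_l$, after a time-dependent translation of $x$ that removes the mean of $u$. We extend $b_l$ by zero to all times. Constants $C,c$ depend only on $d,L,A,\sigma$.

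**Logarithmic convexity.** Let $f(t)=-\log\|\theta(t)\|_{L^2}$. Since $\|\mathcal B\theta\|\le C\|\nabla\theta\|$, we have
$$
\tfrac12\Lambda-C\le f'\le2\Lambda+C \tag{2.2}
$$
and
$$
\Lambda'=-2\,\frac{\|(H-\Lambda)\theta\|^2+\operatorname{Re}\langle\mathcal B\theta,(H-\Lambda)\theta\rangle}{\|\theta\|^2}\le\frac{\|\mathcal B\theta\|^2}{2\|\theta\|^2}\le C\Lambda. \tag{2.3}
$$
In particular, a solution with nonzero $H^1$ data never vanishes.

**Analytic symbols.** A symbol is a family $X=(X_m(k,t))_{m\in\mathbb Z^d}$, holomorphic in $k$ in a strip around $\mathbb R^d$. At each time it acts by
$$
Xe^{ik\cdot x}=\sum_mX_m(k,t)e^{i(k+m)\cdot x}.
$$
Products and adjoints are given by
$$
(XY)_m(k)=\sum_{m_1+m_2=m}X_{m_1}(k+m_2)Y_{m_2}(k),\qquad (X^*)_m(k)=\overline{X_{-m}(\bar k+m)}.
$$
Put $r=\sigma/2$. For $0<\eta\le1$ and $w>0$, define
$$
\|X\|_{\eta,w}=\sum_me^{\eta r|m|}\sup_{t\in\mathbb R,\ |\operatorname{Im}k|<\eta w}|X_m(k,t)|.
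$$
This is a Banach algebra norm. It is increasing in $\eta$ and $w$, is invariant under adjoints, and dominates the operator norm on $L^2(\mathbb T^d)$. We have
$$
[H,X]_m=\omega_mX_m,\qquad \omega_m(k)=2k\cdot m+|m|^2.
$$
The letter $\delta$ stands for either of the two derivations $X\mapsto\partial_tX$ and $X\mapsto[H,X]$.

**Lemma 2.1.** *If $\eta<\eta_1,\eta_2\le1$, then*
$$
\|[X,Y]\|_{\eta,w}\le\frac{C\,\|X\|_{\eta_1,w}\|Y\|_{\eta_2,w}}{w(\eta_1-\eta)(\eta_2-\eta)}.
$$

*Proof.* The coefficient $[X,Y]_m(k)$ is the sum over $m_1+m_2=m$ of
$$
\big(X_{m_1}(k+m_2)-X_{m_1}(k)\big)Y_{m_2}(k)-\big(Y_{m_2}(k+m_1)-Y_{m_2}(k)\big)X_{m_1}(k).
$$
The shifts are real, so they preserve the strip. By Cauchy's estimate, the first difference is at most $|m_2|/((\eta_1-\eta)w)$ times the supremum of $|X_{m_1}|$ on the larger strip. Also
$$
|m_2|e^{\eta r|m_2|}\le C(\eta_2-\eta)^{-1}e^{\eta_2r|m_2|}.
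$$
The second term is symmetric. Summing proves the lemma. $\square$

## 3. Multiscale correctors

Throughout this section $K$ is large and $W=K^{2/3}$.

### 3.1. Removal of distant scales

Define the entire functions
$$
\widetilde\rho_l(k)=(\pi W^2)^{-d/2}\int_{K/4\le|\xi|\le4K}\rho_l(\xi)\,e^{-(k-\xi)\cdot(k-\xi)/W^2}\,d\xi,
$$
and let $B=\sum_lb_l\widetilde\rho_l(D)$. For $|\operatorname{Im}k|\le W$ we have $|\widetilde\rho_l(k)|\le CK$. Hence
$$
B_0=0,\qquad \sup_{t,\ |\operatorname{Im}k|\le W}|B_m(k,t)|\le CKe^{-\sigma|m|}. \tag{3.1}
$$
The Gaussian is radial, and $\rho_l$ is harmonic. The mean value property on the ball of radius $K/4$ around $k$ therefore gives
$$
|\widetilde\rho_l(k)-\rho_l(k)|\le Ce^{-cK^{2/3}}\qquad\text{for real $k$ with } K/2\le|k|\le7K/2. \tag{3.2}
$$

Let $\phi$ be a smooth function on a bounded interval $I$ with
$$
2K^2\le\phi'\le4K^2, \tag{3.3}
$$
and put $P=\partial_t+H+\mathcal B-\phi'$. A *test function* is an element of $L^2(I;H^2)\cap H^1(I;L^2)$ that vanishes at both ends of $I$. Norms of test functions are taken in $L^2(I\times\mathbb T^d)$.

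**Lemma 3.1.** *Every test function $v$ satisfies*
$$
\|(\mathcal B-B)v\|\le C\|Pv\|+Ce^{-cK^{2/3}}\|v\|.
$$

*Proof.* Let
$$
\varrho(k)=\min\{\operatorname{dist}(|k|,[K,3K]),\,K/2\},\qquad z=e^{r\varrho(D)}v.
$$
Since $\varrho$ is $1$-Lipschitz, (1.3) gives $\|e^{r\varrho(D)}\mathcal Bv\|\le C\||D|z\|$.

Let $z_+$ and $z_-$ be the parts of $z$ with $|k|>3K$ and $|k|<K$, and let $z'=z_++z_-$. By (3.3), $\pm(|k|^2-\phi')\ge c(K+|k|)^2$ on these two sets. Pair $e^{r\varrho(D)}Pv$ with $z_+-z_-$ and take real parts. The time derivative integrates to zero, and we obtain
$$
c\|(K+|D|)z'\|^2\le\big(e^{rK/2}\|Pv\|+C\||D|z'\|+CK\|v\|\big)\|z'\|.
$$
As $\|z'\|\le K^{-1}\|(K+|D|)z'\|$, it follows for large $K$ that
$$
\|(K+|D|)z'\|\le Ce^{rK/2}\|Pv\|+C\|v\|.
$$
Let $v'$ be the part of $v$ with $|k|\notin[K/2,7K/2]$. There $\varrho=K/2$, so
$$
\|(K+|D|)v'\|\le C\|Pv\|+Ce^{-rK/2}\|v\|.
$$
Now use $|\rho_l-\widetilde\rho_l|\le C(K+|k|)$ on $v'$, and (3.2) on $v-v'$. $\square$

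### 3.2. Regularized correctors

To eliminate $B$ to first order, one would solve the corrector equation $(\partial_t+\omega_m)G_m=-B_m$. It degenerates where $\omega_m$ and the time frequency are both small. We therefore remove $B$ gradually.

For $m\ne0$, let $\Omega=\omega_m(k)/|m|$ and $\mathsf D=|m|^{-1}\partial_t$. For $s>0$, define
$$
(B_s)_m=e^{-s\Omega^2}e^{s\mathsf D^2}B_m,\qquad (G_s)_m=-|m|^{-1}(\Omega-\mathsf D)(B_s)_m,
$$
where $e^{s\mathsf D^2}$ is the heat semigroup in the variable $t$. The coefficients with $m=0$ are set to zero. From now on, a subscript $s$ on $B$ refers to this family. Since $(\Omega+\mathsf D)(\Omega-\mathsf D)=\Omega^2-\mathsf D^2$,
$$
[\partial_t+H,G_s]=\partial_sB_s. \tag{3.4}
$$

**Lemma 3.2.** *Let $w_s=\min\{s^{-1/2},W\}$. In the norm $\|\cdot\|_{1,w_s}$,*
$$
\|B_s\|\le CK,\qquad \|G_s\|+\|\delta B_s\|\le CKs^{-1/2},\qquad \|\delta G_s\|\le CKs^{-1}.
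$$

*Proof.* If $|\operatorname{Im}k|<w_s$, then $|\operatorname{Im}\Omega|\le2s^{-1/2}$. Thus $|\Omega^ne^{-s\Omega^2}|\le Cs^{-n/2}$ for $n\le2$. The operator $\mathsf D^ne^{s\mathsf D^2}$ has norm at most $Cs^{-n/2}$ on $L^\infty(\mathbb R)$. Finally, $\delta$ acts as $|m|\mathsf D$ or $|m|\Omega$. The claim follows from (3.1) and $\sum_m|m|e^{-r|m|}<\infty$. $\square$

### 3.3. Uniform estimates for the effective operator

**Proposition 3.3.** *Assume that each time derivative of $b_l$ satisfies (1.3) with some finite constant in place of $A$. Then there are symbols $\mathcal U,R,E$, with $\mathcal U$ invertible, such that*
$$
\mathcal U^{-1}(\partial_t+H+B)\,\mathcal U=\partial_t+H+R+E.
$$
*In operator norm, uniformly in $t$,*
$$
\|\mathcal U^{\pm1}\|\le e^{C\sqrt K},\qquad \|E\|\le CK^{2/3},
$$
$$
\|\partial_tR\|+\|[H,R]\|+\|[R^*,R]\|\le CK^{3/2}.
$$
*The constants do not depend on the time derivatives of $b_l$. Both $\mathcal U$ and $\mathcal U^{-1}$ preserve test functions.*

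*Proof.* Let $J=M_0\sqrt K$, with a constant $M_0\ge1$ to be fixed in Step 2, and let $s_*=J^{-2}$. For large $K$ and $s\le s_*$ we have $J\le w_s$. We abbreviate $\|\cdot\|_{\eta,J}$ to $\|\cdot\|_\eta$.

**Step 1: The conjugation.** By Lemma 3.2,
$$
\int_0^{s_*}\|G_s\|_1\,ds\le CK/J. \tag{3.5}
$$
Solve $\partial_s\mathcal U_s=\mathcal U_sG_s$ with $\mathcal U_0=\mathrm{Id}$ in the Banach algebra, and let $\mathcal U=\mathcal U_{s_*}$. Then $\|\mathcal U^{\pm1}\|_1\le e^{CK/J}$.

The coefficients are smooth in time and $\widetilde\rho_l$ has Gaussian decay, so $\|\delta B\|_1$ is finite. Thus $\|\delta G_s\|_1=O(s^{-1/2})$, with a constant depending on $B$, and $\delta\mathcal U_s^{\pm1}$ are bounded. We use this only to justify the computations below and to see that test functions are preserved.

Write
$$
\mathcal U_s^{-1}(\partial_t+H+B)\,\mathcal U_s=\partial_t+H+B_s+E_s.
$$
The $s$-derivative of the left side is its commutator with $G_s$. By (3.4),
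$$
\partial_sE_s=[E_s,G_s]+F_s,\qquad F_s:=[B_s,G_s],
$$
and $E_s$ vanishes at $s=0$. Let $\mathcal A_{s,s'}X$ be the solution at $s'\ge s$ of $\partial_{s'}Y=[Y,G_{s'}]$ with $Y(s)=X$. Then
$$
E_{s_*}=\int_0^{s_*}\mathcal A_{s,s_*}F_s\,ds. \tag{3.6}
$$

**Step 2: Estimate of $\mathcal A_{s,s'}$.** We claim that
$$
\|\mathcal A_{s,s'}X\|_{\eta-1/8}\le2\|X\|_\eta\qquad\text{for }1/4\le\eta\le7/8. \tag{3.7}
$$
The $n$-th term of the Dyson series of $\mathcal A_{s,s'}X$ is the integral of
$$
[\cdots[[X,G_{s_1}],G_{s_2}],\dots,G_{s_n}]
$$
over $s<s_1<\dots<s_n<s'$. Apply Lemma 2.1 $n$ times, lowering $\eta$ by $1/(8n)$ each time and measuring $G_{s_i}$ in $\|\cdot\|_1$. By (3.5), this term has norm at most
$$
\frac1{n!}\Big(\frac{CnK}{J^2}\Big)^n\|X\|_\eta\le\Big(\frac{Ce}{M_0^2}\Big)^n\|X\|_\eta.
$$
We fix $M_0$ so that $Ce/M_0^2\le1/2$. This proves (3.7).

**Step 3: Estimate of the remainder.** Lemma 2.1 with $w=w_s$, Lemma 3.2 and the Leibniz rule for $\delta$ give
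$$
\|F_s\|_{7/8}\le\frac{CK^2}{s^{1/2}w_s},\qquad \|\delta F_s\|_{7/8}\le\frac{CK^2}{s\,w_s}. \tag{3.8}
$$
We split (3.6) and set
$$
E=\int_0^{W^{-2}}\mathcal A_{s,s_*}F_s\,ds,\qquad R=B_{s_*}+\int_{W^{-2}}^{s_*}\mathcal A_{s,s_*}F_s\,ds.
$$
In the first integral $w_s=W$, so $\|E\|_{1/2}\le CK^2/W^2=CK^{2/3}$. In the second $w_s=s^{-1/2}$, so $\|F_s\|_{7/8}\le CK^2$ and
$$
\|R\|_{1/2}\le CK+CK^2/J^2\le CK.
$$

Applying $\delta$ to the equation that defines $\mathcal A$, we find
$$
\delta(\mathcal A_{s,s_*}F_s)=\mathcal A_{s,s_*}\delta F_s+\int_s^{s_*}\mathcal A_{s',s_*}\big[\mathcal A_{s,s'}F_s,\ \delta G_{s'}\big]\,ds'.
$$
For $s\ge W^{-2}$, the estimates (3.7) and (3.8) and Lemmas 2.1 and 3.2 now yield
$$
\|\delta(\mathcal A_{s,s_*}F_s)\|_{1/2}\le CK^2s^{-1/2}+\frac{CK^3}{J}\log\frac{s_*}{s}.
$$
Integrating in $s$ and adding $\delta B_{s_*}$, we get
$$
\|\delta R\|_{1/2}\le C\Big(KJ+\frac{K^2}{J}+\frac{K^3}{J^3}\Big)\le CK^{3/2}.
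$$
Finally, Lemma 2.1 gives $\|[R^*,R]\|_{1/4}\le CK^2/J\le CK^{3/2}$. $\square$

## 4. Optimal lower bounds

### 4.1. A Carleman estimate

**Theorem 4.1.** *There is $\Gamma>0$ such that, for all large $K$, if $\phi$ satisfies (3.3) and $\phi''=\Gamma K^{3/2}$ on $I$, then*
$$
\|v\|\le e^{C\sqrt K}\|Pv\|\qquad\text{for every test function } v.
$$

*Proof.* Mollifying $b_l$ in time preserves our assumptions, and $Pv$ converges in $L^2$ as the mollification is removed. So we may apply Proposition 3.3.

Let $Q=\partial_t+H+R-\phi'$. Then
$$
[Q^*,Q]=2\phi''+[-\partial_t+H,R]+[R^*,\partial_t+H]+[R^*,R].
$$
For smooth compactly supported $z$,
$$
\|Qz\|^2\ge\|Qz\|^2-\|Q^*z\|^2=\langle[Q^*,Q]z,z\rangle\ge(2\Gamma-C)K^{3/2}\|z\|^2.
$$
Fix $\Gamma$ with $2\Gamma-C\ge1$. By density, $\|Qz\|\ge K^{3/4}\|z\|$ for all test functions. Since $\|E\|\le CK^{2/3}$, it follows that $\|(Q+E)z\|\ge\|z\|$ for large $K$.

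Take $z=\mathcal U^{-1}v$. As $\mathcal U$ commutes with $\phi'(t)$, Proposition 3.3 and Lemma 3.1 give
$$
\|v\|\le e^{C\sqrt K}\|(\partial_t+H+B-\phi')v\|\le Ce^{C\sqrt K}\big(\|Pv\|+e^{-cK^{2/3}}\|v\|\big).
$$
The last term is absorbed when $K$ is large. $\square$

### 4.2. Growth of the Dirichlet quotient

**Lemma 4.2.** *There are $c_0>0$, $C_1\ge2$ and $K_0$ such that, for every solution of (2.1) and every $K\ge K_0$,*
$$
\Lambda(t_0)\le K^2\quad\Longrightarrow\quad\Lambda(t)\le C_1K^2\ \text{ for } t_0\le t\le t_0+c_0\sqrt K.
$$

*Proof.* Let $N(t)=f(t+1)-f(t)$. By (2.2) and (2.3),
$$
N(t)\le C(\Lambda(t)+1),\qquad \Lambda(t+1)\le C(N(t)+C).
$$
Moreover, (2.3) controls $\Lambda$ on $[t_0,t_0+2]$. After multiplying $K$ by a constant, it is therefore enough to show that
$$
N(t_0)\le K^2\quad\Longrightarrow\quad N(t)\le5K^2\ \text{ for } t_0+1\le t\le t_0+\Gamma^{-1}\sqrt K. \tag{4.1}
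$$

On $I=[t_0,t_0+2\Gamma^{-1}\sqrt K]$, choose $\phi$ with $\phi'(t_0)=2K^2$ and $\phi''=\Gamma K^{3/2}$. Then (3.3) holds. Put
$$
g(t)=\phi(t)-f(t)=\log\|e^{\phi(t)}\theta(t)\|_{L^2(\mathbb T^d)}.
$$
By (2.2), $g'\le5K^2$.

Let $t_0+1\le t_1\le t_2$ with $t_2+1/K\in I$. Choose a cutoff $\chi$ supported in $[t_0,t_2+1/K]$, equal to $1$ on $[t_0+1/K,t_2]$, with $|\chi'|\le CK$. Apply Theorem 4.1 to $v=\chi e^\phi\theta$, for which $Pv=\chi'e^\phi\theta$. On the support of $\chi'$ we have $g\le\max\{g(t_0),g(t_2)\}+5K$. On $[t_1-1/K,t_1]$ we have $g\ge g(t_1)-5K$. Hence
$$
g(t_1)\le\max\{g(t_0),g(t_2)\}+C_2K. \tag{4.2}
$$

Assume $N(t_0)\le K^2$. Then $g(t_0+1)\ge g(t_0)+K^2$. For $t$ as in (4.1) and large $K$, (4.2) with $(t_1,t_2)=(t_0+1,t)$ gives
$$
g(t)\ge g(t_0+1)-C_2K>g(t_0)+C_2K.
$$
Now (4.2) with $(t_1,t_2)=(t,t+1)$ forces $g(t+1)\ge g(t)-C_2K$. Thus $N(t)\le4K^2+C_2K\le5K^2$. $\square$

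*Proof of Theorem 1.1.* We prove (1.4) and (1.5) for (2.1). Define
$$
L_0=\max\{\Lambda(0),K_0^2\},\qquad L_n=C_1^nL_0,\qquad T_0=0,\qquad T_{n+1}=T_n+c_0L_n^{1/4}.
$$
By Lemma 4.2 and induction, $\Lambda\le L_{n+1}$ on $[T_n,T_{n+1}]$. If $n\ge1$ and $t$ lies in this interval, then $t\ge c_0L_{n-1}^{1/4}$, so $L_{n+1}\le C_1^2c_0^{-4}t^4$. This proves (1.4). Integrating (2.2) gives (1.5). $\square$

### 4.3. Application to the Navier–Stokes equations

*Proof of Corollary 1.3.* The attractor consists of complete bounded trajectories. By the theorem of Foias and Temam [FT], for an analytic force these satisfy (1.3) with the same constants at all times.

Let $u_1(t),u_2(t)$ be the trajectories through the given points, and let $\zeta=\operatorname{curl}(u_1-u_2)$. After rescaling time,
$$
\partial_t\zeta-\Delta\zeta+\nu^{-1}u_1\cdot\nabla\zeta+\nu^{-1}\nabla(\operatorname{curl}u_2)\cdot\nabla^\perp\Delta^{-1}\zeta=0.
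$$
The functions $k_l/|k|^2$ are harmonic in $\mathbb R^2\setminus\{0\}$. So this equation has the form (2.1), with a smaller $\sigma$.

Let $\Lambda$ be the Dirichlet quotient of $\zeta$, and suppose that $\Lambda(0)$ is large. Applying (1.4) from the initial time $-t$, we obtain
$$
\Lambda(-t)\ge c\Lambda(0)\qquad\text{for } 0\le t\le T:=c\Lambda(0)^{1/4}.
$$
By (2.2), $\|\zeta(-T)\|\ge\exp(c\Lambda(0)^{5/4})\|\zeta(0)\|$. The left side is uniformly bounded, and $\|\zeta(0)\|=\|\nabla w\|\ge\|w\|$. Hence, for suitable $C$ and $M$, and whether or not $\Lambda(0)$ is large,
$$
\frac{\|\Delta w\|^2}{\|\nabla w\|^2}=\Lambda(0)\le C\Big(\log\frac M{\|w\|}\Big)^{4/5}.
$$
Finally, $\|\nabla w\|^2\le\|w\|\|\Delta w\|$ implies
$$
\frac{\|\nabla w\|^2}{\|w\|^2}\le\frac{\|\Delta w\|}{\|w\|}\le\Lambda(0).\qquad\square
$$

## 5. Counterexamples

It suffices to prove Theorem 1.2 for $d=2$, since the flow and the solution extend trivially to further variables. We construct a complex solution $\Theta$ and take its real part at the end.

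Let $m\in\mathbb Z^2\setminus\{0\}$, $e=m/|m|$ and $y=e\cdot x$. We use the divergence-free shear flows
$$
u=U(y,t)\,e^\perp,
$$
where $U$ is real and has period $2\pi/|m|$. For $k\in\mathbb Z^2$, put $\xi=k\cdot e$ and $q=k\cdot e^\perp$, and assume $q\neq0$. If $e^{-i\xi y}a(y,t)$ has period $2\pi/|m|$, then
$$
\Theta=e^{iq\,e^\perp\cdot x-q^2t}a(y,t)
$$
is a function on $\mathbb T^2$ with Fourier support in $k+\mathbb Zm$. It solves (1.1) exactly when
$$
a_t=a_{yy}-iqUa. \tag{5.1}
$$

Write $\langle\cdot\rangle$ for the mean in $y$. A *pair* $(a,U)$ is a smooth solution of (5.1) with $U$ real and $\langle U\rangle=0$. The *free wave* of frequency $\xi$ is the pair $(e^{i\xi y-\xi^2t},0)$. For periodic functions we use the Banach algebra norm
$$
|h|_\sigma=\sum_{\tau\in|m|\mathbb Z}|\widehat h(\tau)|e^{\sigma|\tau|}.
$$
The operator $\partial_y^{-1}$ has norm at most $1$ on mean-zero functions. The bound $|U|_\sigma\le A$ implies (1.3).

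### 5.1. Exact transfer between two modes

**Lemma 5.1.** *There are absolute constants $\gamma_0,C$ with the following property. Let $0<\gamma\le\gamma_0$, $j\ge1$ and $j/2\le|\xi|\le2j$. Let $(a,U)$ be a pair on an interval $I$ of length $1/j$, where $a=e^{i\xi y+\psi}$, the function $\psi$ is periodic, and*
$$
|\partial_y^l\partial_t^n(\psi-\langle\psi\rangle)|_\sigma\le\gamma j^{1+n}\qquad(l\le3,\ n\le2). \tag{5.2}
$$
*Then there is a pair $(\widetilde a,\widetilde U)$ on $I$ with $|q\widetilde U|_\sigma\le C\gamma j^2$ that equals the free wave of frequency $\xi$ near a prescribed end of $I$ and equals $(a,U)$ near the other end. Both equalities hold up to a nonzero constant factor in the first component.*

*Proof.* Let $\chi(t)$ be $0$ near the prescribed end and $1$ near the other, with $0\le\chi\le1$ and $|\chi^{(n)}|\le Cj^n$ for $n\le2$. Put
$$
\alpha=\chi\operatorname{Re}(\psi-\langle\psi\rangle),\qquad h=\alpha_{yy}+\alpha_y^2-\alpha_t.
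$$
By (5.2),
$$
|h|_\sigma+|h_y|_\sigma\le C\gamma j^2,\qquad |h_t|_\sigma\le C\gamma j^3.
$$
The mean $\langle\sqrt{\lambda+h}\rangle$ is strictly increasing in $\lambda$ wherever $\lambda+h>0$. For small $\gamma_0$ there is therefore a unique smooth real function $\lambda(t)$ with $\langle\sqrt{\lambda+h}\rangle=|\xi|$. It satisfies $|\lambda-\xi^2|\le C\gamma j^2$. Since $\lambda'$ is a weighted average of $-h_t$, we also have $|\lambda'|\le C\gamma j^3$.

Define
$$
p=\operatorname{sgn}(\xi)\sqrt{\lambda+h},\qquad \Phi=\xi y+\partial_y^{-1}(p-\xi)+2\int^t\langle\alpha_yp\rangle\,dt,
$$
$$
\widetilde a=\exp\Big(\alpha-\int^t\lambda\,dt+i\Phi\Big),\qquad q\widetilde U=-\Phi_t+p_y+2\alpha_yp.
$$
Then
$$
\frac{\widetilde a_t-\widetilde a_{yy}}{\widetilde a}=(p^2-\lambda-h)+i(\Phi_t-p_y-2\alpha_yp)=-iq\widetilde U,
$$
and $\langle\widetilde U\rangle=0$. So $(\widetilde a,\widetilde U)$ is a pair. Expanding the square root in the Banach algebra gives
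$$
|p|_\sigma\le Cj,\qquad |p_y|_\sigma\le C\gamma j,\qquad |p_t|_\sigma\le C\gamma j^2.
$$
Hence $|q\widetilde U|_\sigma\le C\gamma j^2$.

Where $\chi$ vanishes identically, we obtain a multiple of the free wave. Consider now the part of $I$ where $\chi\equiv1$. The real part of (5.1) for $a$ reads
$$
(\xi+\operatorname{Im}\psi_y)^2=-\partial_t\langle\operatorname{Re}\psi\rangle+h.
$$
The function $\xi+\operatorname{Im}\psi_y$ has the sign of $\xi$ and has mean $\xi$. By uniqueness of $\lambda$, it equals $p$. Thus $\widetilde a/a$ depends only on $t$. By (5.1), its logarithmic derivative is $-iq(\widetilde U-U)$, which has mean zero. So $\widetilde a/a$ is constant and $\widetilde U=U$. $\square$

**Lemma 5.2.** *There are absolute constants $\gamma_1,C$ with the following property. Let $0<\gamma\le\gamma_1$ and $\mu>0$, and let $j$ be sufficiently large in terms of $\gamma,\mu,\sigma$. Suppose that $|qU|_\sigma\le\gamma j^2$ and that $(a_1,U)$, $(a_2,U)$ are pairs for all $t\in\mathbb R$, of the form*
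$$
a_n=\exp\big(i\xi_ny-\lambda_nt+\psi_n(y-Vt)\big),\qquad n=1,2,
$$
*with periodic $\psi_n$ and real $V$. Assume that $\xi_1-\xi_2\in|m|\mathbb Z$ and*
$$
j/2\le|\xi_n|\le2j,\qquad |V|\le4j,\qquad |\lambda_n|\le5j^2,\qquad |\partial_y^l\psi_n|_\sigma\le\gamma j\quad(l\le5).
$$
*If*
$$
\operatorname{Re}(\lambda_1-\lambda_2)\ge\mu j^2, \tag{5.3}
$$
*then there is a pair that starts as the free wave of frequency $\xi_1$ and ends as a nonzero multiple of the free wave of frequency $\xi_2$. It lives on an interval of length $T_1/j$, where $T_1=T_1(\mu,\sigma)$, and its velocity satisfies $|q\widetilde U|_\sigma\le C\gamma j^2$.*

*Proof.* Consider the pair $(a_1+a_2,U)$, and let $T=(4\sigma+3)/\mu$. For $t\le-T/j$, (5.3) gives
$$
|a_2/a_1|_\sigma\le\exp(4\sigma j+2\gamma j-\mu Tj)\le e^{-j}.
$$
The derivatives of $a_2/a_1$ that occur in (5.2) obey the same bound up to a power of $j$. On $[-(T+1)/j,-T/j]$, write
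$$
a_1+a_2=\exp\big(i\xi_1y-\lambda_1t+\psi_1(y-Vt)+\log(1+a_2/a_1)\big).
$$
For large $j$, (5.2) holds with $17\gamma$ in place of $\gamma$. Lemma 5.1 joins the free wave of frequency $\xi_1$ to a multiple of this pair.

We follow that multiple until time $T/j$. On $[T/j,(T+1)/j]$ we have $|a_1/a_2|_\sigma\le e^{-j}$, and Lemma 5.1 joins it to a multiple of the free wave of frequency $\xi_2$. Take $T_1=2T+2$. $\square$

### 5.2. A shear that favors the higher mode

For free waves, (5.3) forces $|\xi_2|<|\xi_1|$. A traveling shear can reverse this order.

**Lemma 5.3.** *Let $m=(0,1)$. For every $\gamma\in(0,\gamma_1]$ there are $\eta\in(0,1/100)$ and $\mu>0$ such that, for all large integers $j$, the hypotheses of Lemma 5.2 can be met with*
$$
\xi_1=j,\qquad \xi_2=-\lceil(1+\eta)j\rceil.
$$

*Proof.* Let $g(y)=\cos y-\cos2y$, so that
$$
\langle g\rangle=0,\qquad\langle g^2\rangle=1,\qquad\langle g^3\rangle=-3/4.
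$$
For a small $\varepsilon>0$, take $V=4j$ and $qU=\varepsilon j^2g(y-Vt)$. We look for a solution
$$
a=\exp\big(ij\beta y-j^2\ell t+\psi(y-Vt)\big),\qquad \psi=j\,\partial_y^{-1}p,\qquad\langle p\rangle=0,
$$
with real $|\beta|\le2$. With $z=2+i\beta$, equation (5.1) becomes
$$
j^{-1}p'+2zp+p^2=i\varepsilon g+\beta^2-\ell.
$$
Equivalently,
$$
\ell=\beta^2-\langle p^2\rangle,\qquad p=(j^{-1}\partial_y+2z)^{-1}\big(i\varepsilon g-p^2+\langle p^2\rangle\big).
$$
The multiplier of $(j^{-1}\partial_y+2z)^{-1}$ has modulus at most $1/4$. For small $\varepsilon$, the contraction principle gives a solution with $|p|_{2\sigma}\le C_\sigma\varepsilon$, uniformly in $j$ and $\beta$. Hence $|\partial_y^l\psi|_\sigma\le C_\sigma\varepsilon j$ for $l\le5$.

On trigonometric polynomials of degree at most four, the same inverse equals $(2z)^{-1}+O(1/j)$. Iterating twice, we find
$$
p=p_1-\frac{p_1^2-\langle p_1^2\rangle}{2z}+O(\varepsilon^3+\varepsilon/j),\qquad p_1=\frac{i\varepsilon g}{2z}.
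$$
Consequently,
$$
\ell(\beta)=\beta^2-\langle p_1^2\rangle+\frac{\langle p_1^3\rangle}{z}+O(\varepsilon^4+1/j)
=\beta^2+\frac{\varepsilon^2}{4z^2}+\frac{3i\varepsilon^3}{32z^4}+O(\varepsilon^4+1/j). \tag{5.4}
$$
The real parts of the first two terms are even in $\beta$. Since $(2\pm i)^4=-7\pm24i$, we have $\operatorname{Re}(iz^{-4})=\pm24/625$ at $\beta=\pm1$. Thus
$$
\operatorname{Re}\ell(1)-\operatorname{Re}\ell(-1)=\frac{9}{1250}\,\varepsilon^3+O(\varepsilon^4+1/j).
$$

Fix $\varepsilon$ so small that the bounds on $U$ and $\psi$ in Lemma 5.2 hold and the term $O(\varepsilon^4)$ is negligible. The explicit terms in (5.4) are Lipschitz in $\beta$. So there are $\eta,\mu>0$, with $\eta<1/100$, such that for all large $j$,
$$
\operatorname{Re}\ell(1)-\operatorname{Re}\ell(\beta)\ge\mu\qquad\text{for }-1-2\eta\le\beta\le-1.
$$
Take $\beta=1$ for $a_1$ and $\beta=\xi_2/j$ for $a_2$. $\square$

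By the reflection $y\mapsto-y$, the same statement holds with both signs reversed.

### 5.3. Optimality of the rate

*Proof of Theorem 1.2.* Fix a small $\gamma$, and let $j_K=\lceil4\sqrt K\rceil$. For each large integer $K$, we move the mode $(K,j_K)$ to a nonzero multiple of the mode $(K+1,j_{K+1})$.

**Step 1: Raising the frequency.** Take $m=(0,1)$, so that $|q|=K$. Apply Lemmas 5.3 and 5.2 repeatedly. Each application reverses the sign of the second component of the frequency and multiplies its size by $1+\eta+o(1)$. After an odd number of applications, bounded in terms of $\eta$, we reach the mode $(K,-j')$ with
$$
5\sqrt K\le j'\le6\sqrt K.
$$
This takes a time comparable to $K^{-1/2}$. Throughout, $|U|_\sigma\le C\gamma$.

**Step 2: Passing to the next column.** Let
$$
k_1=(K,-j'),\qquad k_2=(K+1,j_{K+1}),\qquad m=k_2-k_1=(1,j'+j_{K+1}).
$$
The two vectors have the same transverse component $q$. Their longitudinal components are
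$$
\xi_1=\frac{K-j'(j'+j_{K+1})}{|m|},\qquad \xi_2=\frac{K+1+j_{K+1}(j'+j_{K+1})}{|m|}.
$$
Since $|m|\ge9\sqrt K$, both $|\xi_1|$ and $|\xi_2|$ lie in $[j'/2,2j']$ for large $K$. Moreover $|\xi_1|\le j'$, so
$$
q^2=K^2+j'^2-\xi_1^2\ge K^2.
$$
Finally,
$$
\xi_1^2-\xi_2^2=j'^2-j_{K+1}^2-2K-1\ge6K\ge j'^2/6.
$$
Thus Lemma 5.2 applies to the two free waves, with $U=0$, $j=j'$ and $\mu=1/6$. It moves $k_1$ to $k_2$ in a time comparable to $K^{-1/2}$, again with velocity bounded by $C\gamma$ in the norm $|\cdot|_\sigma$.

**Step 3: Completion of the proof.** Choose $\gamma$ with $C\gamma\le A$. Concatenate these stages for all $K\ge K_1$, where $K_1$ is large, starting from
$$
\Theta(0)=e^{ik\cdot x},\qquad k=(K_1,j_{K_1}).
$$
The velocity vanishes near every junction, so it is smooth. It is real and divergence-free, and it satisfies (1.3).

Stage $K$ lasts a time comparable to $K^{-1/2}$. Hence the stages cover $[0,\infty)$, and $t\le C\sqrt K$ during stage $K$. During that stage, the Fourier support of $\Theta$ lies on a line at distance $|q|\ge K$ from the origin.

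Let $\theta=\operatorname{Re}\Theta$. It solves (1.1) with $\theta(0)=\cos(k\cdot x)$, and it never vanishes, by (2.2) and (2.3). During stage $K$ its Fourier support lies in $\{|k'|\ge K\}$. Therefore
$$
\Lambda(t)\ge K^2\ge ct^4.
$$
Integrating (1.2) gives $\|\theta(t)\|_{L^2}\le e^{-ct^5}\|\theta(0)\|_{L^2}$, with a smaller $c$. $\square$
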